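\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\gep}{\varepsilon}
\newcommand{\gG}{\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sm}{\mathsf{m}}

\begin{document}

\title[Coupling sensitivity of chaos]{Coupling sensitivity of chaos: the Lyapunov spectrum of expanding maps in the weak coupling limit}
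\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ copies of an expanding circle map, coupled with strength $\gep$ along a strongly connected graph. Daido observed in 1984 that weak coupling splits the Lyapunov exponents of chaotic systems by an amount of order $1/\log(1/\gep)$. We prove this law with sharp constants, for all $N$ exponents and with no sign condition on the coupling. The constants are distinct, and they are determined by the graph through a Brownian ground state problem. For the directed ring we compute them: the spectrum is asymptotically equally spaced. The proof extends to deterministic signed matrix products the hard wall approximation used by Collin, Giacomin and Hu for the random field Ising chain.

\bigskip
\noindent\emph{AMS subject classification (2020 MSC)}: 37D25, 37H15, 37L60, 60K37, 82B44
\end{abstract}

\maketitle

\section{The model and the results}

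\subsection{Weakly coupled expanding maps}
Let $\T=\R/\Z$ and let $f:\T\to\T$ be a $C^2$ map with $f'>1$. It has a fixed point, which we take as the origin, and a unique absolutely continuous invariant probability $\sm$. Set
\begin{equation}\label{eq:sigma}
\lambda:=\int\log f'\,d\sm,\qquad
\sigma^2:=\lim_{n\to\infty}\frac1n\int\Big(\sum_{t=0}^{n-1}\log f'\circ f^t-n\lambda\Big)^2d\sm .
\end{equation}
We assume $\sigma>0$. This only excludes the case in which $\log f'$ is cohomologous to a constant.

Fix a strongly connected directed graph without loops on $\{1,\dots,N\}$, $N\ge2$, and write $i\to j$ for its edges. Let $h:\T^N\to\R^N$ be a $C^2$ function such that $h_i$ depends only on $x_i$ and on the $x_j$ with $i\to j$. The coupled system is
\begin{equation}
F_\gep(x)_i:=f(x_i)+\gep h_i(x),\qquad x\in\T^N .
\end{equation}
We ask that every edge be active at the synchronized fixed point:
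\begin{equation}\label{eq:hyp}
\partial_jh_i(0)\neq0\quad\text{whenever }i\to j .
\end{equation}
This condition is open and dense among the couplings with the given graph. An example to keep in mind is
\[
f(x)=2x+a\sin 2\pi x,\quad 0<|a|<\frac1{2\pi},\qquad h_i(x)=\sum_{j:\,i\to j}\sin2\pi(x_j-x_i).
\]

For small $\gep$ the map $F_\gep$ is expanding. It therefore has a unique absolutely continuous invariant probability $\sm_\gep$, which is ergodic \cite[Ch.~11]{VO}. Let $\lambda_1(\gep)\ge\dots\ge\lambda_N(\gep)$ be its Lyapunov exponents. They all equal $\lambda$ when $\gep=0$, and our aim is to describe how they separate.

Since $F_\gep$ is uniformly expanding and smooth in $\gep$, one might expect a separation of order $\gep$. Daido \cite{D1,D2} found instead, numerically and heuristically, that for coupled chaotic systems it is of order $1/\gG$, where
\begin{equation}
\gG:=\log(1/\gep).
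\end{equation}
He named the effect \emph{coupling sensitivity of chaos}. It is regarded in physics as a universal law, see \cite{PP}. We are not aware of a proof for a deterministic coupled system.

\subsection{The Brownian ground state}
For $0\le k\le N$ let $\cI_k$ be the set of $k$-element subsets of $\{1,\dots,N\}$, seen as configurations of $k$ particles. We write $I\to J$, and call this a \emph{move}, if $J=(I\setminus\{i\})\cup\{j\}$ with $i\in I$, $j\notin I$ and $i\to j$. Let $d(I,J)$ be the least number of moves leading from $I$ to $J$. It is finite (see \S\ref{sec:tm}), and $\sd$ denotes its maximum on $\cI_k$.

A \emph{$k$-path} on $[0,L]$ consists of times $0=t_0\le t_1\le\dots\le t_{m+1}=L$ and of configurations $I_0\to\dots\to I_m$. For a continuous $b:[0,L]\to\R^N$ we put $b_I:=\sum_{i\in I}b_i$. For $c>0$ we set
\begin{equation}\label{eq:H}
H^{(k)}_{L,c}(b):=\sup_{k\text{-paths}}\Big\{\sum_{r=0}^m\big(b_{I_r}(t_{r+1})-b_{I_r}(t_r)\big)-cm\Big\},
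\end{equation}
and we call the quantity in braces the \emph{gain} of the path. If $B$ is a standard Brownian motion in $\R^N$, then by Lemma~\ref{lem:H}
\begin{equation}\label{eq:beta}
\lim_{L\to\infty}\frac1LH^{(k)}_{L,c}(B)=\frac{\beta_k}c\qquad\text{a.s. and in }L^1,
\end{equation}
where $\beta_k$ depends only on $k$ and on the graph. Clearly $\beta_0=\beta_N=0$. We define
\begin{equation}
\gamma_k:=\beta_k-\beta_{k-1},\qquad k=1,\dots,N.
\end{equation}

For $N=2$ and $k=1$, a path is an Ising configuration in a random field and a move is a domain wall. Away from the endpoints, the optimal walls sit at the $2c$-extrema of $B_1-B_2$ in the sense of Neveu and Pitman \cite{NP}. This is the Fisher configuration of \cite{FLM,CGH}.

\subsection{The main result}

\begin{theorem}\label{th:main}
Assume $\sigma>0$ and \eqref{eq:hyp}. For every $k=1,\dots,N$, as $\gep\searrow0$,
\begin{equation}
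\lambda_k(\gep)=\lambda+\frac{\gamma_k\,\sigma^2}{\log(1/\gep)}+o\Big(\frac1{\log(1/\gep)}\Big).
\end{equation}
\end{theorem}

So the map enters only through $\lambda$ and $\sigma^2$, and the coupling only through its graph. The next statement describes the constants.

\begin{proposition}\label{th:const}
\textup{(i)} For every strongly connected graph, $\gamma_1>\gamma_2>\dots>\gamma_N$ and $\sum_k\gamma_k=0$.

\textup{(ii)} For the directed ring $1\to2\to\dots\to N\to1$,
\begin{equation}
\gamma_k=\frac{N+1-2k}{N}.
\end{equation}
\end{proposition}

In particular the Lyapunov spectrum is simple for small $\gep>0$, and every gap is of order exactly $1/\gG$. For two units we obtain Daido's law in the form
\[
\lambda_{1}(\gep)-\lambda\sim\lambda-\lambda_2(\gep)\sim\frac{\sigma^2}{2\log(1/\gep)}.
\]
The example above shows that individual exponents need not be H\"older continuous along an analytic family of analytic expanding maps.

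\subsection{Discussion of the result and overview of the paper}

\subsubsection{The main arguments in brief}
We start from an idea of Collin, Giacomin and Hu \cite{CGH}. They consider products of positive $2\times2$ matrices whose off-diagonal entries are of relative size $e^{-\gG}$. They show that the logarithm of the ratio of the two coordinates is close to a random walk stopped by hard walls at $\pm\gG$. They also show that the hard wall recursion computes a ground state, whose domains have length of order $\gG^2$.

We apply this idea to the exterior powers of $DF_\gep$. There are three steps.
\begin{enumerate}
\item Along random backward orbits, the logarithms of the diagonal products are close to sums of independent walks. The off-diagonal entries are $O(\gep^{d(I,J)})$. The triangle inequality then bounds the growth from above by \eqref{eq:H}.
\item The off-diagonal entries change sign: by periodicity, $\partial_jh_i$ has mean zero. So the lower bound, which in \cite{CGH} rests on positivity, could be destroyed by cancellations. Proposition~\ref{th:wall} shows that the hard wall recursion is nevertheless a lower bound with high probability. This is the main new step.
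\item Rare cancellations are harmless, because the upper bound also applies to the inverse matrices.
\end{enumerate}

\subsubsection{Relation with earlier work}
Livi, Politi and Ruffo \cite{LPR} and Cecconi and Politi \cite{CP} related coupling sensitivity to directed polymers, within random matrix approximations. Zillmer, Ahlers and Pikovsky \cite{ZAP} replaced chaos by white noise and solved the resulting model for two units. Theorem~\ref{th:main} confirms their constant.

The rigorous results that we know concern independent random coefficients.
\begin{itemize}
\item For $2\times2$ matrices, sharp $1/\gG$ asymptotics are in \cite{GG,Co,DSS}, and \cite{CGG} treats the white noise model.
\item In higher dimension, Steinsaltz and Tuljapurkar \cite{ST} estimate the top exponent of nonnegative matrices with small off-diagonal entries. Cranston, Mountford and Shiga \cite{CMS} obtain sharp logarithmic asymptotics for the parabolic Anderson model. The use of a Brownian optimization such as \eqref{eq:H}, together with scaling, comes from that literature.
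\item For general i.i.d.\ products, continuity of the exponents is proved in \cite{AEV} and moduli of continuity in \cite{TV,LV,Ba}. A non-H\"older example is in \cite{DKS}. These works give bounds rather than asymptotics.
\end{itemize}
Theorem~\ref{th:main} needs neither independence nor positivity, and it covers the whole spectrum in every dimension. Section~\ref{sec:cancel} borrows the use of holonomies along homoclinic orbits from Bonatti and Viana \cite{BV}, but no bunching assumption is made.

We do not treat non-uniformly hyperbolic units, such as the logistic map, or the limit in which $N\to\infty$ before $\gep\to0$.

\subsubsection{Organization of the paper}
Section~\ref{sec:setup} introduces the backward orbits and the transfer matrices. In Section~\ref{sec:wall} we state the hard wall estimate and deduce Theorem~\ref{th:main} from it. That estimate is proved in Section~\ref{sec:cancel}. Appendices~\ref{app:A} and~\ref{app:B} concern only the Brownian problem, and contain the two parts of Proposition~\ref{th:const}.

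Throughout, $\gep$ is small, and $C$ denotes constants that depend only on $f$, $h$ and the graph.

\section{Backward orbits and transfer matrices}\label{sec:setup}

\subsection{The backward chain}
Lift $f$ to $\R$ with $f(0)=0$, and lift $F_\gep$ to a diffeomorphism of $\R^N$. Let $D$ be the degree of $f$ and let $\cA:=\{0,\dots,D-1\}^N$. For $a\in\cA$ set $\phi_a(x):=F_\gep^{-1}(x+a)$. The points $\phi_a(x)$ represent the preimages of $x$ on the torus. Each $\phi_a$ maps $Q:=[-1,2]^N$ into itself and contracts distances by a factor $\theta<1$ that does not depend on $\gep$.

For a word $w=a_1\cdots a_n$ and $x\in Q$ we write $\phi_w:=\phi_{a_n}\circ\dots\circ\phi_{a_1}$ and $x_t:=\phi_{a_1\cdots a_t}(x)$. Let $\bar x_t$ be the point obtained when $\gep=0$ and $x=0$. By contraction,
\begin{equation}\label{eq:shadow}
|x_t-\bar x_t|\le C(\theta^t+\gep).
\end{equation}
The following quantities depend only on the word:
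\[
S_i(t):=\sum_{s=1}^t\big(\log f'(\bar x_{s,i})-\lambda\big),\qquad S_I:=\sum_{i\in I}S_i,
\]
\[
\Omega(w):=\max_{I\subset\{1,\dots,N\}}\ \max_{0\le s,t\le n}|S_I(t)-S_I(s)|.
\]
By \eqref{eq:shadow}, deleting a prefix of $w$ changes each increment $S_I(t)-S_I(s)$ along the remaining letters by at most $C$.

The density $\rho_\gep$ of $\sm_\gep$ is continuous. By the standard distortion estimate, $C^{-1}\le\rho_\gep\le C$ uniformly in $\gep$. The formula
\begin{equation}\label{eq:Px}
\bP_x(w):=\frac{\rho_\gep(x_n)}{\rho_\gep(x)}\prod_{t=1}^n\frac1{\det DF_\gep(x_t)}
\end{equation}
defines a law on words under which $(x_t)$ is a Markov chain. On the torus, this chain leaves $\sm_\gep$ invariant.

Let $\bbP$ be the law of the infinite word when $\gep=0$ and $x\in[0,1)^N$ has law $\sm^{\otimes N}$. Under $\bbP$ the word is stationary and $S_1,\dots,S_N$ are independent.

\begin{lemma}\label{lem:walk}
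\textup{(i)} There is a constant $C_1$ such that $\bP_x(w)\le C_1\bbP(w)$ for all $x\in Q$ and all words of length at most $1/\gep$.

\textup{(ii)} Under $\bbP$, the linearly interpolated process $(S(nt)/(\sigma\sqrt n))_{t\ge0}$ converges in law to $B$ as $n\to\infty$.

\textup{(iii)} $\bbP(\Omega(a_1\cdots a_n)\ge u)\le C\exp(-u^2/(Cn))$ for all $n\ge1$ and $u>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:shadow} and \eqref{eq:Px}, both probabilities in (i) are within a constant factor of $\prod_{t,i}f'(\bar x_{t,i})^{-1}$.

The transition operator $P$ of one uncoupled coordinate is the normalized transfer operator of $f$, which has a spectral gap on Lipschitz functions. Hence $\log f'-\lambda=\chi-P\chi$ for a bounded $\chi$. It follows that $S_i$ stays within a constant of a martingale with bounded, stationary and ergodic increments of variance $\sigma^2$. Now (ii) is the martingale invariance principle and (iii) is the maximal Azuma--Hoeffding inequality.
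\end{proof}

\subsection{The transfer matrices}\label{sec:tm}
Fix $k\in\{1,\dots,N\}$ and write $\cI=\cI_k$. We work with the $\cI\times\cI$ matrices
\[
A(x):=e^{-k\lambda}\wedge^kDF_\gep(x),\qquad M_w(x):=A(x_1)\cdots A(x_n).
\]
They satisfy $M_{vw}(x)=M_v(x)M_w(\phi_vx)$. By the chain rule, $M_w(x)=e^{-nk\lambda}\wedge^kDF^n_\gep(x_n)$. Therefore
\begin{equation}\label{eq:lyap}
\lambda_1(\gep)+\dots+\lambda_k(\gep)-k\lambda=\lim_{n\to\infty}\frac1n\int_{[0,1)^N}\bE_x\big[\log\|M_{a_1\cdots a_n}(x)\|\big]\,\sm_\gep(dx).
\end{equation}
We use the $\ell^1$ norm on row vectors and the associated norm $\|M\|:=\max_I\sum_J|M_{IJ}|$.

Suppose that a simple directed path of length $r$ joins $i\in I$ to $j\notin I$. Then $r$ moves lead from $I$ to $(I\setminus\{i\})\cup\{j\}$: advance the last particle on the path to $j$, then the previous one to the place just vacated, and so on. This shows that $d$ is finite.

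It also bounds the minors of $DF_\gep$. A bijection $\tau:I\to J$ contributes to $A_{IJ}$ only if $i\to\tau(i)$ for each $i$ that it does not fix. If there are $m$ such $i$, the contribution is divisible by $\gep^m$. These $m$ edges form disjoint cycles and simple paths from $I\setminus J$ to $J\setminus I$, so $m\ge d(I,J)$.

It is therefore natural to rescale the entries. We set
\[
\widehat M_{IJ}:=\gep^{-d(I,J)}M_{IJ},\qquad \|M\|_*:=\|\widehat M\|\ge\|M\|.
\]
The map $M\mapsto\widehat M$ turns the matrix product into the product
\begin{equation}\label{eq:prod}
(\alpha\alpha')_{IK}:=\sum_J\gep^{\,d(I,J)+d(J,K)-d(I,K)}\alpha_{IJ}\alpha'_{JK}.
\end{equation}
Call $\fA_\gep$ the space $\R^{\cI\times\cI}$ with this product. The exponents in \eqref{eq:prod} are nonnegative. So $\|\cdot\|_*$ is submultiplicative, and $\fA_\gep$ is also defined for $\gep=0$, with $0^0=1$.

Let $(e_{IJ})$ be the canonical basis, and let $\fN_r$ be the span of the $e_{IJ}$ with $d(I,J)\ge r$. In $\fA_0$ we have $\fN_r\fN_s\subset\fN_{r+s}$ and $\fN_{\sd+1}=0$. In particular, taking the diagonal is a homomorphism on $\fA_0$, and an element with positive diagonal is invertible.

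By the discussion above, $\widehat A(x)$ is a polynomial in $\gep$ whose coefficients are Lipschitz and periodic in $x$. Moreover
\begin{equation}\label{eq:diag}
A(x)_{II}=(1+O(\gep))\,e^{-k\lambda}\prod_{i\in I}f'(x_i).
\end{equation}
By continuity at $\gep=0$ we get $\|A(x)^{\pm1}\|_*\le C$. This in turn gives $(A^{-1})_{II}A_{II}=1+O(\gep)$.

\subsection{First growth estimates}
Each entry of $M_w(x)$ is a sum over sequences $(I_0,\dots,I_n)$. Suppose that such a sequence changes value $m$ times, and put $m':=\sum_td(I_{t-1},I_t)\ge m$. For $n\le1/\gep$, \eqref{eq:shadow} and \eqref{eq:diag} give
\begin{equation}\label{eq:path}
\prod_{t=1}^n|A(x_t)_{I_{t-1}I_t}|\le C^{m+1}\gep^{m'}\exp\Big(\sum_{t=1}^n\big(S_{I_t}(t)-S_{I_t}(t-1)\big)\Big).
\end{equation}
There are at most $C(Cn)^m$ sequences with $m$ changes.

The next lemma says that the off-diagonal entries have little effect as long as the walks oscillate by less than a fraction of $\gG$.

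\begin{lemma}\label{lem:conf}
Let $w$ have length $n\le\gG^3$ and satisfy $\Omega(w)\le2\gG/5$. Then for all $x\in Q$ and $I\in\cI$,
\[
\|M_w(x)^{\pm1}\|_*\le C\big((n+1)e^{\Omega(w)}\big)^{\sd+1},\qquad M_w(x)_{II}\ge C^{-1}e^{S_I(n)}.
\]
\end{lemma}

\begin{proof}
Put $X:=C(n+1)e^{\Omega(w)}$, so that $\gep X\le1/2$. By \eqref{eq:path}, the sequences from $I$ to $J$ with $m$ changes contribute at most $X^{m+1}\gep^{\max(m,d(I,J))}$ to $M_w(x)_{IJ}$. Hence
\[
\|M_w(x)\|_*\le C\sum_{m\ge0}X^{m+1}\gep^{(m-\sd)_+}\le CX^{\sd+1}.
\]
The same expansion applies to $A(x_n)^{-1}\cdots A(x_1)^{-1}$, with $-S$ in place of $S$.

On the diagonal, the constant sequence contributes at least $C^{-1}e^{S_I(n)}$, and $S_I(n)\ge-\Omega(w)$. All other sequences have $m\ge2$. Together they contribute at most $2X^3\gep^2=o(e^{-\Omega(w)})$.
\end{proof}

\begin{lemma}\label{lem:L2}
For all $T\ge1$ and $x\in Q$, the variable $\max_\pm\log\|M_{a_1\cdots a_T}(x)^{\pm1}\|$ has norm at most $C(\gG+T/\gG)$ in $L^2(\bP_x)$.
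\end{lemma}

\begin{proof}
The variable is nonnegative and subadditive. By the Markov property and Minkowski's inequality we may therefore assume $T\le\gG^2$.

Cut the word into pieces of length $\lceil\gG^2/q\rceil$, the last one possibly shorter. Let $\nu$ be the least $q$ for which every piece has $\Omega\le2\gG/5$. The increments of $S$ are bounded, so $\nu\le C\gG$. Lemma~\ref{lem:walk} gives $\bP_x(\nu>q)\le Cqe^{-q/C}$. By Lemma~\ref{lem:conf}, the variable is at most $C\gG\nu$.
\end{proof}

\section{The hard wall recursion}\label{sec:wall}

\subsection{The hard wall estimate}
Let $\xi$ be a row vector and $l_I:=\log|\xi_I|$. The hard wall recursion first lifts each $l_J$ to the walls imposed by the other coordinates, and then lets it follow its own walk:
\begin{equation}\label{eq:wall}
l_J\ \longmapsto\ \max_I\big(l_I-\gG d(I,J)\big)+S_J(n).
\end{equation}
For $N=2$ and $k=1$, the first operation stops $l_1-l_2$ at $\pm\gG$, as in \cite{CGH}. With high probability the true evolution is at least \eqref{eq:wall}, up to a constant, whatever $\xi$ is.

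\begin{proposition}\label{th:wall}
For every $\delta>0$ there are $K$ and $\gep_1>0$ with the following property. Let $0<\gep\le\gep_1$, $\gG\le n\le\gG^3$, $x\in Q$, $\xi\in\R^{\cI}$ and $J\in\cI$. Then the set $\cE$ of words $w\in\cA^n$ such that
\[
\Omega(w)\le\gG/3\quad\text{and}\quad|(\xi M_w(x))_J|<K^{-1}e^{S_J(n)}\max_I\gep^{d(I,J)}|\xi_I|
\]
satisfies $\bP_x(\cE)\le\delta$.
\end{proposition}

The proof is in Section~\ref{sec:cancel}.

\subsection{Proof of Theorem~\ref{th:main}}
It suffices to show, for each $k$, that the limit \eqref{eq:lyap} equals $(\beta_k\sigma^2+o(1))/\gG$. We drop $k$ from $\beta_k$ and $H^{(k)}$, and we fix $\delta\in(0,1)$.

\subsubsection{Choice of the scales}
Choose $c\in(0,1)$ with $\beta/c<\beta+\delta/2$. Let $H^{[q]}_L$ be defined as $H_{L,1}$, with moves allowed only at multiples of $L/q$. Let $\mathcal O$ be the set of continuous $b:[0,L]\to\R^N$ such that
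\[
H_{L,c}(b)<(\beta+\delta)L,\qquad H_L^{[q]}(b)>(\beta-\delta)L,
\]
and such that each $b_I$, $I\subset\{1,\dots,N\}$, oscillates by less than $1/4$ on each of the $q$ cells of the grid.

By Lemma~\ref{lem:H}, $\mathcal O$ is open. By the same lemma we can choose first an integer $L\ge(\sd+1)/\delta$, and then $q$, so that $B\in\mathcal O$ with probability greater than $1-\delta$. Set
\[
n:=\Big\lfloor\frac{L\gG^2}{q\sigma^2}\Big\rfloor,\qquad T:=qn,\qquad b^\gG(t):=\frac1\gG S(tT/L).
\]
By Lemma~\ref{lem:walk}, for small $\gep$ we have $\bP_x(b^\gG\notin\mathcal O)\le C_1\delta$ for all $x\in Q$. Below, $w$ is a word of length $T$.

\subsubsection{The upper bound}
A sequence $(I_t)$ as in \eqref{eq:path} defines a $k$-path with $m'$ moves, in which the intermediate configurations are occupied for zero time. So the right-hand side of \eqref{eq:path} is at most $C^{m+1}\gep^{(1-c)m}\exp(\gG H_{L,c}(b^\gG))$. Since $T\gep^{1-c}\to0$, the sum over all sequences converges. On $\{b^\gG\in\mathcal O\}$ we obtain
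\begin{equation}\label{eq:up}
\log\|M_w(x)\|\le\gG H_{L,c}(b^\gG)+C\le(\beta+2\delta)L\gG .
\end{equation}

\subsubsection{The lower bound}
Let $\|\xi\|=1$ and cut $w$ into $q$ blocks of length $n$. Let $l^{(r)}_J$ be the logarithm of the modulus of the $J$-th coordinate of $\xi M_{a_1\cdots a_{rn}}(x)$.

Apply Proposition~\ref{th:wall}, with $\delta/(q|\cI|)$ in place of $\delta$, to each $J$ and to each block conditionally on the previous ones. On $\{b^\gG\in\mathcal O\}$ every block has $\Omega\le\gG/4+C\le\gG/3$. So on this event, outside a set of probability $\delta$, we have for all $r$ and $J$
\[
l^{(r)}_J\ge\max_I\big(l^{(r-1)}_I-\gG d(I,J)\big)+S_J(rn)-S_J((r-1)n)-\log K-C.
\]
We iterate along a path that attains $H^{[q]}_L(b^\gG)$, starting from a coordinate with $|\xi_I|\ge1/|\cI|$. For small $\gep$ this gives
\begin{equation}\label{eq:low}
\log\|\xi M_w(x)\|\ge\gG\big(H^{[q]}_L(b^\gG)-\sd\big)-q(\log K+C)-C\ge(\beta-2\delta)L\gG .
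\end{equation}

\subsubsection{Conclusion}
By \eqref{eq:up} and \eqref{eq:low}, both $\log\|M_w(x)\|$ and $\log\|\xi M_w(x)\|$ are within $2\delta L\gG$ of $\beta L\gG$, outside an event of probability $C\delta$. By Lemma~\ref{lem:L2}, both have $L^2$ norm at most $CL\gG$. By the Cauchy--Schwarz inequality, both expectations are therefore within $C\sqrt\delta L\gG$ of $\beta L\gG$, uniformly in $x$ and $\xi$.

Now take words of length $jT$ and use the Markov property at the multiples of $T$. For the upper bound use submultiplicativity of the norm. For the lower bound follow the image of $\xi$. This shows that \eqref{eq:lyap} lies between the two numbers $(\beta\pm C\sqrt\delta)L\gG/T$. Since $L\gG/T\sim\sigma^2/\gG$ and $\delta$ is arbitrary, the theorem follows.\qed

\section{The control of cancellations}\label{sec:cancel}

For $k=N$, Proposition~\ref{th:wall} is contained in Lemma~\ref{lem:conf}. So we assume $k<N$.

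The plan is to replace a short piece of the word by many alternatives whose matrices are in general position. A nonzero linear form can be small on only a few of them. Such a replacement also displaces the rest of the orbit, and we deal with this first.

\subsection{Dependence on the starting point}
For a finite or infinite word $w$ put
\[
\Sigma(w):=\sum_{0\le t<|w|}\theta^t\big((t+1)e^{\Omega(a_1\cdots a_t)}\big)^{2\sd+2}.
\]
By Lemma~\ref{lem:walk}(iii) and the Borel--Cantelli lemma, $\Omega(a_1\cdots a_t)=o(t)$ almost surely under $\bbP$. Hence $\Sigma$ of the infinite word is almost surely finite, and it bounds $\Sigma$ of every prefix.

\begin{lemma}\label{lem:hol}
If $|w|\le\gG^3$ and $\Omega(w)\le2\gG/5$, then for all $x,y\in Q$
\[
\|M_w(x)M_w(y)^{-1}-1\|_*\le\exp\big(C\Sigma(w)|x-y|\big)-1.
\]
\end{lemma}

\begin{proof}
Write $M_t:=M_{a_1\cdots a_t}(y)$. Then $M_w(x)M_w(y)^{-1}$ is the product, from left to right over $t=1,\dots,|w|$, of the factors
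\[
M_{t-1}\,A(x_t)A(y_t)^{-1}\,M_{t-1}^{-1}.
\]
We have $\|A(x_t)A(y_t)^{-1}-1\|_*\le C\theta^t|x-y|$. Lemma~\ref{lem:conf} bounds $\|M_{t-1}^{\pm1}\|_*$, and the claim follows by submultiplicativity.
\end{proof}

\subsection{Words in general position}\label{sec:gp}
In this subsection $\gep=0$. We write $A$ for $\widehat A$, and all products are taken in $\fA_0$.

The branch $\phi_0$ fixes the origin. There $A_*:=A(0)$ is a positive scalar times $\su=1+\mathsf n$, with $\mathsf n\in\fN_1$. If $I\to J$ through the edge $i\to j$, then $\mathsf n_{IJ}=\pm\partial_jh_i(0)/f'(0)$. So by \eqref{eq:hyp}
\begin{equation}\label{eq:n}
\mathsf n_{IJ}\ne0\quad\text{whenever }I\to J.
\end{equation}
Since $\mathsf n$ is nilpotent, $\su^t:=\exp(t\log\su)$ is a polynomial in $t\in\R$, and
\begin{equation}\label{eq:poly}
\|A_*^t\|\,\|A_*^{-t}\|\le C(1+t)^{2\sd},\qquad t=0,1,\dots
\end{equation}

Let $0^p$ be the word made of $p$ zero letters. The element $M_{0^p}(y)A_*^{-p}$ is the product over $t=1,\dots,p$ of the factors $A_*^{t-1}A(\phi_0^ty)A_*^{-t}$. By \eqref{eq:poly}, the $t$-th factor is $1+O(t^{2\sd}\theta^t)$ in Lipschitz norm on $Q$. The product thus converges uniformly to a Lipschitz function $V(y)$ with positive diagonal, and $V(0)=1$. For a finite word $z$ we define
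\begin{equation}\label{eq:U}
U_z(y):=\lim_{p\to\infty}M_{z0^p}(y)A_*^{-|z|-p}=M_z(y)V(\phi_zy)A_*^{-|z|}.
\end{equation}
The limit is uniform in $y$, and appending zeros to $z$ does not change $U_z$.

\begin{lemma}\label{lem:gp}
For every $y\in Q$, the elements $U_z(y)$ are not contained in a finite union of proper linear subspaces of $\fA_0$.
\end{lemma}

\begin{proof}
Suppose they are. Then some product $\Pi$ of nonzero linear forms vanishes at $V(y)^{-1}U_z(y)$ for every $z$.

\emph{Step 1: elements with different diagonals.} For a word $z$ in the single-site alphabet $\{0,\dots,D-1\}$, consider the sum
\[
\alpha:=\sum_{t\ge1}\big(\log f'(\bar x_t)-\log f'(0)\big)
\]
along $z00\cdots$. The terms with $t>|z|$ have a uniformly bounded sum. If $\alpha$ vanished for every $z$, we would have $S_1(n)=n(\log f'(0)-\lambda)+O(1)$ for all words, which contradicts $\sigma>0$.

So fix $z$ with $\alpha\ne0$. Let $z^{(i)}$ be the word equal to $z$ at site $i$ and to zero at the other sites, and put $g_i:=U_{z^{(i)}}(0)$. By \eqref{eq:diag},
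\begin{equation}\label{eq:gi}
(g_i)_{II}=\exp(\alpha\ind_{i\in I}).
\end{equation}

\emph{Step 2: $\Pi$ vanishes on a group.} The expression $V(x)^{-1}M_w(x)V(\phi_wx)$ is multiplicative under concatenation of words. It equals $A_*^p$ when $w=0^p$, and for fixed $w$ it is Lipschitz in $x$.

Fix $i_1,\dots,i_m$ and take $w=0^{p_1}z^{(i_1)}\cdots0^{p_m}z^{(i_m)}$. Let $t_s$ be the number of letters that precede the $s$-th inserted word. When that word begins, the orbit is at distance $O(\theta^{p_s})$ from $0$. Therefore
\[
V(y)^{-1}U_w(y)=\prod_{s=1}^m\su^{t_s}\big(g_{i_s}+O(\theta^{p_s})\big)\su^{-t_s}.
\]
The function $\Pi(\prod_s\su^{t_s}g_{i_s}\su^{-t_s})$ is a polynomial in $(p_1,\dots,p_m)$. By the last display, it tends to $0$ along the integer multiples of every vector with positive integer entries. Hence it is the zero polynomial, and it vanishes for all real $t_1,\dots,t_m$.

Repeating factors, we get
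\begin{equation}\label{eq:Pi}
\Pi\Big(\prod_{s=1}^m\su^{t_s}g_{i_s}^{r_s}\su^{-t_s}\Big)=0
\end{equation}
for all positive integers $r_s$. The $g_i$ have positive spectrum, so their real powers are defined. In each variable $r_s$, the left-hand side of \eqref{eq:Pi} is a finite combination of functions $r^je^{\kappa r}$ with $\kappa$ real. Such a combination has finitely many zeros unless it vanishes identically. So \eqref{eq:Pi} holds for all real $r_s$.

Thus $\Pi$ vanishes on the group $\mathcal G$ generated by the elements $\su^tg_i^r\su^{-t}$. This group is an increasing union of images of real analytic maps on Euclidean spaces: let $(i_s)$ run through $1,\dots,N$ more and more times. On each image one factor of $\Pi$ vanishes identically. Since there are finitely many factors, one of them vanishes on all of $\mathcal G$. The linear span $\fB$ of $\mathcal G$ is therefore a proper subspace of $\fA_0$.

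\emph{Step 3: $\fB=\fA_0$.} The space $\fB$ is a unital subalgebra. It is stable under conjugation by $\su^t$, hence under the commutator with $\log\su$. By \eqref{eq:gi} its diagonals separate the points of $\cI$. So for each $I$ it contains an element $b_I\in e_{II}+\fN_1$. If $I\to J$, it also contains
\[
b_I\,[\log\su,b_J]\,b_J\in\mathsf n_{IJ}e_{IJ}+\fN_2 .
\]
We use \eqref{eq:n} and multiply such elements along a shortest sequence of moves. This shows that $\fB$ meets $e_{IJ}+\fN_{d(I,J)+1}$ for all $I$ and $J$. Elements of this form make up a basis of $\fA_0$, which contradicts Step 2.
\end{proof}

\subsection{Proof of Proposition~\ref{th:wall}}

\subsubsection{Choice of the constants}
Choose $R\ge|\cI|^2$ and $K_0$ such that
\begin{equation}\label{eq:RK}
C_1\Big(\frac{|\cI|^2}R+\bbP(\Sigma>K_0)\Big)\le\frac\delta2 .
\end{equation}
For each $y\in Q$, Lemma~\ref{lem:gp} lets us pick $R$ words, one after another, so that any $|\cI|^2$ of the corresponding $U_z(y)$ form a basis of $\fA_0$. The same words work in a neighborhood of $y$.

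By compactness, and after appending zeros, we get $n_1$, $\eta>0$ and families $\cW(y)$ of $R$ words of length $n_1$ with the following property. If $\psi$ is a linear form on $\R^{\cI\times\cI}$ whose largest coefficient has modulus $|\psi|$, then
\begin{equation}\label{eq:few}
\#\big\{z\in\cW(y):\ |\psi(U_z(y))|<2\eta|\psi|\big\}<|\cI|^2 .
\end{equation}

We now return to $\gep>0$, with $A_*=A(0)$. Let $p$ be an integer and $n_0:=n_1+p$. Call a word $w'$ \emph{regular} if $|w'|\le\gG^3$, $\Omega(w')\le2\gG/5$ and $\Sigma(w')\le K_0$. For $z\in\cW(y)$ and regular $w'$, define $X_z$ by
\begin{equation}\label{eq:X}
M_{z0^pw'}(y)=X_z\,A_*^{n_0}M_{w'}(0).
\end{equation}
Explicitly,
\[
X_z=\big(M_{z0^p}(y)A_*^{-n_0}\big)\big(A_*^{n_0}YA_*^{-n_0}\big),\qquad Y: =M_{w'}(\phi_{z0^p}y)M_{w'}(0)^{-1}.
\]

Let first $\gep\to0$ and then $p\to\infty$. By \eqref{eq:U}, the rescaled first factor tends to $U_z(y)$. Next, $|\phi_{z0^p}y|\le C(\theta^p+\gep)$. So Lemma~\ref{lem:hol} and \eqref{eq:poly} show that the second factor tends to $1$ in $\|\cdot\|_*$. Both limits are uniform in $y$, $z$ and $w'$. We can therefore fix $p$ so that, for small $\gep$,
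\begin{equation}\label{eq:close}
\sum_{I,I'}\big|(\widehat X_z-U_z(y))_{II'}\big|\le\eta .
\end{equation}

There is $\kappa>0$ such that $\bP_y(v)\ge\kappa$ for all $y\in Q$, all small $\gep$ and all words $v$ of length $n_0$. Fix $m$ with $(m\kappa)^{-1/2}\le\delta/2$. Below, $C'$ denotes constants that may also depend on $m$ and $n_0$. We take $\gep$ so small that $\gG>mn_0$.

\subsubsection{Few alternatives lead to a cancellation}
Let $v$ be a word of length at most $(m-1)n_0$, and put $y:=\phi_vx$. Let $w'$ be a word of length $n-|v|-n_0$ with $\Sigma(w')\le K_0$. We claim that, for a suitable $K$,
\begin{equation}\label{eq:claim}
\#\{z\in\cW(y):\ vz0^pw'\in\cE\}<|\cI|^2 .
\end{equation}
We may assume that this set is not empty. Then $\Omega(w')\le\gG/3+C$, so $w'$ is regular.

For a row vector $\xi'$ and a column vector $\zeta$, put
\[
[\xi',\zeta]:=\max_{I,I'}|\xi'_I|\,\gep^{d(I,I')}\,|\zeta_{I'}|.
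\]
This is the largest modulus of a coefficient of the linear form $\widehat X\mapsto\xi'X\zeta$. By the triangle inequality for $d$,
\begin{equation}\label{eq:bracket}
\max\big([\xi'M,\zeta],[\xi',M\zeta]\big)\le|\cI|\,\|M\|_*\,[\xi',\zeta].
\end{equation}

Let $\zeta$ be the $J$-th column of $M_{w'}(0)$. By \eqref{eq:X},
\[
(\xi M_{vz0^pw'}(x))_J=\psi(\widehat X_z),\qquad\text{where}\quad\psi(\widehat X):=\xi M_v(x)\,X\,A_*^{n_0}\zeta .
\]
The form $\psi$ does not depend on $z$. Apply \eqref{eq:bracket} to $M_v(x)^{-1}$ and $A_*^{-n_0}$, and then Lemma~\ref{lem:conf} to $\zeta_J$. This gives
\[
|\psi|\ge\frac{[\xi,\zeta]}{C'}\ge\frac{|\zeta_J|}{C'}\max_I\gep^{d(I,J)}|\xi_I|\ge\frac1{C'}\,e^{S_J(n)}\max_I\gep^{d(I,J)}|\xi_I| .
\]
Here $S_J(n)$ may be computed along any of the words $vz0^pw'$, because the prefix $vz0^p$ has length at most $mn_0$.

Take $K:=C'/\eta$, with the last value of $C'$. If $vz0^pw'\in\cE$, then $|\psi(\widehat X_z)|<\eta|\psi|$. By \eqref{eq:close} this implies $|\psi(U_z(y))|<2\eta|\psi|$. So \eqref{eq:claim} follows from \eqref{eq:few}.

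\subsubsection{From counting to probability}
Consider the martingale $Z_s:=\bP_x(\cE\mid a_1,\dots,a_{sn_0})$. It takes values in $[0,1]$, so there is $s<m$ with $\bE_x[(Z_{s+1}-Z_s)^2]\le1/m$. Write $v=a_1\cdots a_{sn_0}$. Every continuation $v'\in\cA^{n_0}$ has conditional probability at least $\kappa$. Hence
\begin{equation}\label{eq:mart}
\bE_x\Big[\max_{v'}\big|\bP_x(\cE\mid vv')-Z_s\big|\Big]\le(m\kappa)^{-1/2}\le\frac\delta2 .
\end{equation}

Given $vv'$, the law of the remaining letters is at most $C_1\bbP$, by Lemma~\ref{lem:walk}(i). With $y=\phi_vx$, \eqref{eq:claim} and \eqref{eq:RK} then yield
\[
\min_{v'}\bP_x(\cE\mid vv')\le\frac{C_1}R\sum_{z\in\cW(y)}\bbP(w':\,vz0^pw'\in\cE)\le\frac\delta2 .
\]
Together with \eqref{eq:mart}, this gives $\bP_x(\cE)=\bE_x[Z_s]\le\delta$.\qed

\appendix

\section{Brownian ground state estimates}\label{app:A}

\begin{lemma}\label{lem:H}
The functionals $H_{L,c}$ and $H^{[q]}_L$ are continuous for the uniform norm, and $H^{[q]}_L(b)\to H_{L,1}(b)$ as $q\to\infty$. Moreover \eqref{eq:beta} holds, with $0\le\beta_k<\infty$.
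\end{lemma}

\begin{proof}
Given $b$, cut $[0,L]$ into $\nu$ cells on which every $b_I$ oscillates by less than $c/2$. This property persists in a neighborhood of $b$. A path with $m$ moves has gain at most $(m+\nu)c/2-cm$, while a constant path has gain at least $-\nu c/2$. So only paths with $m\le2\nu$ matter, and $H_{L,c}$ is Lipschitz near $b$.

The functional $H^{[q]}_L$ is a maximum of finitely many continuous functions. Rounding the times of a path to the grid shows that it converges to $H_{L,1}$.

Under concatenation of time intervals, $H_{L,1}$ is subadditive and $H_{L,1}-\sd$ is superadditive. Let $\nu$ now be the least number of equal cells of $[0,1]$ on which all $B_I$ oscillate by at most $1$. Then $\nu$ has exponential tails, and $|H_{L,1}(B)|\le\nu$ for all $L\le1$. Kingman's theorem gives \eqref{eq:beta} for $c=1$, and Brownian scaling gives it for every $c$. Constant paths show that $\beta_k\ge0$.
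\end{proof}

\begin{proof}[Proof of Proposition~\ref{th:const}\textup{(i)}]
The sum of the $\gamma_k$ is $\beta_N=0$. It remains to show that $2\beta_k>\beta_{k-1}+\beta_{k+1}$ for $0<k<N$. Take a $(k-1)$-path $I^-$ and a $(k+1)$-path $I^+$ on $[0,L]$, with $L$ an integer. We turn them into two $k$-paths, and then improve these.

List the moves of both paths in chronological order. Form a network with one layer of $N$ vertices for each stage. Two consecutive layers are joined by the arcs from $i$ to $i$ and by the arc of the corresponding move. The two paths add up to an integer flow $y$ of value $2k$. It carries at most $2$ through each vertex and exactly $1$ on each move arc.

By the integrality theorem for network flows, there is an integer flow $y'$ of value $k$ with $|y'-y/2|\le1/2$ on every arc and through every vertex. Then $y'$ and $y-y'$ carry at most $1$ through each vertex, so they define $k$-paths $I'$ and $I''$. Each move is made by exactly one of them, and at each stage
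\[
\ind_{I'}+\ind_{I''}=\ind_{I^-}+\ind_{I^+}.
\]
The total gain is therefore unchanged. Moreover $I'\ne I''$ at all times, because the right-hand side takes the value $1$ somewhere.

Fix $I^*\in\cI_k$ and $s:=4\sd+4$. Call $[r,r+1]$ \emph{steep} if
\[
|B_i(r+t)-B_i(r)-st\ind_{i\in I^*}|\le\frac1{4k}\qquad\text{for all }i\text{ and all }t\in[0,1].
\]
This event has probability $p>0$. On a steep interval, one of $I'$ and $I''$ differs from $I^*$ at least half of the time. If that path makes $m$ moves in $[r,r+1)$, its gain there is at most
\[
s(k-\tfrac12)+\tfrac12(m+1)-m\le s(k-\tfrac12)+\tfrac12 .
\]
Let it instead go to $I^*$ at time $r$, stay there, and rejoin its old course at time $r+1$. Its gain there becomes at least $sk-\frac12-2\sd$, an improvement of at least $1$.

Hence $2H^{(k)}_{L,1}-H^{(k-1)}_{L,1}-H^{(k+1)}_{L,1}$ is at least the number of steep intervals. Taking expectations and dividing by $L$ gives $2\beta_k-\beta_{k-1}-\beta_{k+1}\ge p$.
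\end{proof}

\section{The directed ring: a positive temperature approach}\label{app:B}

We prove Proposition~\ref{th:const}(ii) in the equivalent form $\beta_k=k(N-k)/N$, for $0<k<N$. We do so by solving a positive temperature version of \eqref{eq:H}.

For $N=2$ this is the model solved in \cite{ZAP,CGG}. The function $W$ below is the superpotential of the Grassmannian of Marsh and Rietsch \cite{MR}. The use of such a function as the potential of a polymer measure is inspired by O'Connell \cite{OC}. Sites are taken modulo $N$.

\subsection{The partition function}
Consider the Stratonovich equation
\begin{equation}\label{eq:sde}
dp_J=p_J\circ dB_J+\gep\sum_{I:\,I\to J}p_I\,dt,\qquad J\in\cI_k.
\end{equation}
Its solution is $p(t)=p(0)\cZ_t$, where $\cZ_t$ is the positive matrix
\[
\cZ_t(I,J)=\sum_{m\ge0}\gep^m\sum_{I=I_0\to\dots\to I_m=J}\ \int_{0<t_1<\dots<t_m<t}e^{\sum_r(B_{I_r}(t_{r+1})-B_{I_r}(t_r))}\,dt_1\cdots dt_m .
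\]
Let $\ell(\gG):=\lim_t t^{-1}\log\|\cZ_t\|$, which exists by Kingman's theorem. We claim that
\begin{equation}\label{eq:ell}
\lim_{\gG\to\infty}\gG\,\ell(\gG)=\beta_k .
\end{equation}

For the upper bound take $c=\gG-2\log\gG$. Then $\|\cZ_t\|\le\exp(H_{t,c}(B)+Nt\gG^{-2})$, so $\ell(\gG)\le\beta_k/c+N\gG^{-2}$.

For the lower bound, the diagonal entries are supermultiplicative. Hence $\ell(\gG)\ge T^{-1}\bbE\log\cZ_T(I,I)$ for every $T$. Take $T=L\gG^2$ and write $B(t)=\gG b(t/\gG^2)$, with $b$ a standard Brownian motion. Restricting the integral to a neighborhood of a given path shows that
\[
\liminf_{\gG\to\infty}\gG^{-1}\log\cZ_T(I,I)\ge H_{L,1}(b)-2\sd .
\]
Also $\gG^{-1}\log\cZ_T(I,I)\ge b_I(L)$, so Fatou's lemma applies. Letting $L\to\infty$ proves \eqref{eq:ell}.

\subsection{A measure on the positive Grassmannian}
Let $\mathrm{Gr}_+$ be the set of $k$-planes in $\R^N$ whose Pl\"ucker coordinates $p_J$ can be chosen all positive. Equation \eqref{eq:sde} is induced on $\wedge^k\R^N$ by diagonal noise and by the shift $e_i\mapsto e_{i+1}$ for $i<N$, $e_N\mapsto(-1)^{k-1}e_1$. It therefore defines a diffusion that never leaves $\mathrm{Gr}_+$. The generator is $\mathcal L=\frac12\sum_jD_j^2+\gep X$, where the vector fields are given by
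\[
D_jp_J=\ind_{j\in J}\,p_J,\qquad Xp_J=\sum_{I:\,I\to J}p_I .
\]

The interval $J_i:=\{i,\dots,i+k-1\}$ has a single predecessor, namely $J_i^-:=(J_i\setminus\{i\})\cup\{i-1\}$. Put
\[
r_i:=p_{J_i^-}/p_{J_i},\qquad W:=\sum_{i=1}^Nr_i .
\]
We will use the three-term Pl\"ucker relation. If $a,b,c,e$ are in cyclic order and $E$ is a set of $k-2$ other sites, then
\begin{equation}\label{eq:plu}
p_{Eac}\,p_{Ebe}=p_{Eab}\,p_{Ece}+p_{Eae}\,p_{Ebc}.
\end{equation}

Take $a=i-1$ and $b=i$ in \eqref{eq:plu}. It shows that the ratio $p_{E'\cup\{i-1\}}/p_{E'\cup\{i\}}$ increases when an element of $E'$ is replaced by an earlier one in the order $i+1,i+2,\dots,i-2$. So this ratio is at most $r_i$. Hence $p_I/p_J\le W$ whenever $I\to J$, and
\begin{equation}\label{eq:ratio}
p_I/p_J\le(1+W)^{\sd}\qquad\text{for all }I,J.
\end{equation}

We need two classical facts on total positivity.
\begin{itemize}
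\item In the chart $p_{J_1}=1$, the set $\mathrm{Gr}_+$ is identified with the set of $k\times(N-k)$ matrices $(x_{ab})$ all of whose minors are positive. These minors are the Pl\"ucker coordinates \cite[\S3]{Po}.
\item Let $\Delta_{ab}$ be the minor on $\min(a,b)$ consecutive rows and columns with lower right corner $(a,b)$. All minors are positive if and only if all $\Delta_{ab}$ are positive \cite{GP}.
\end{itemize}
The $\Delta_{ab}$ with $a=k$ or $b=N-k$ are the $p_{J_i}$ with $i\neq1$.

The map $(x_{ab})\mapsto(\Delta_{ab})$ is triangular, with $\partial\Delta_{ab}/\partial x_{ab}=\Delta_{a-1,b-1}$ and the convention $\Delta_{0b}=\Delta_{a0}=1$. So $y:=(\log\Delta_{ab})$ is a system of global coordinates from $\mathrm{Gr}_+$ onto $\R^{k(N-k)}$. In these coordinates Lebesgue measure is
\[
\omega:=dy=\frac{\prod_{a,b}dx_{ab}}{\prod_ip_{J_i}} .
\]
The $x_{ab}$ are Laurent polynomials in the $\Delta_{ab}$. With \eqref{eq:ratio}, this gives $e^{|y|/C}-1\le W\le Ce^{C|y|}$. Consequently, for large $\gG$,
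\begin{equation}\label{eq:Xi}
C^{-1}\gG^{k(N-k)}\le\Xi(\gG):=\int e^{-\gep W}d\omega\le C\gG^{k(N-k)} .
\end{equation}

\subsection{Invariance and conclusion}
The measure $\omega$ is the quotient by $GL_k$ of Lebesgue measure on $k\times N$ matrices divided by $\prod_i|p_{J_i}|$. So the vector field induced by a linear map $Y$ of $\R^N$ has $\omega$-divergence $k\operatorname{tr}Y-\sum_iY\log p_{J_i}$. This equals $0$ for $D_j$ and $-W$ for $X$.

From the definitions, $D_jW=r_{j+1}-r_j$ and $\sum_jD_j^2W=2W$. We also claim that
\begin{equation}\label{eq:XW}
XW=\sum_i(r_ir_{i+1}-r_i^2)=-\frac12\sum_j(D_jW)^2 .
\end{equation}
For $k=1$ we have $Xr_i=r_{i-1}r_i-r_i^2$, and for $k=N-1$ we have $Xr_i=r_ir_{i+1}-r_i^2$. In the other cases $J_i^-$ has two predecessors. With $E=\{i+2,\dots,i+k-1\}$ we get
\[
Xr_i=\alpha_i+\alpha_i'-r_i^2,\qquad
\alpha_i:=\frac{p_{E\cup\{i-1,i\}}}{p_{J_i}},\qquad
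\alpha'_i:=\frac{p_{E\cup\{i-2,i+1\}}}{p_{J_i}} .
\]
Relation \eqref{eq:plu} for $i-1,\,i,\,i+1,\,i+k$ reads $r_ir_{i+1}=\alpha_i+\alpha'_{i+1}$. Summing over $i$ proves \eqref{eq:XW}.

The formal adjoint of $\mathcal L$ with respect to $\omega$ therefore satisfies
\[
e^{\gep W}\mathcal L^*e^{-\gep W}=-\gep W+\frac{\gep^2}2\sum_j(D_jW)^2+\gep^2XW+\gep W=0 .
\]
We now use Echeverr\'{\i}a's theorem \cite[Th.~4.9.17]{EK}. It implies that, when the martingale problem for $\mathcal L$ on $C_c^\infty$ is well posed, any probability that annihilates $\mathcal L(C_c^\infty)$ is invariant. Here the coefficients are smooth and there is no explosion. So $\Xi^{-1}e^{-\gep W}\omega$ is an invariant probability.

Start the diffusion from this law. By \eqref{eq:sde},
\[
\log p_{J_i}(t)-\log p_{J_i}(0)=B_{J_i}(t)+\gep\int_0^tr_i(s)\,ds .
\]
The vector $p(0)$ is positive and the ratios of the coordinates are stationary. So the left-hand side divided by $t$ tends to $\ell(\gG)$ in probability. By the ergodic theorem, $\ell(\gG)=\gep\,\bbE[r_i]$. Summing over $i$, we get
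\[
N\ell(\gG)=\gep\,\bbE[W]=\frac d{d\gG}\log\Xi(\gG).
\]
By \eqref{eq:ell}, $\log\Xi(\gG)/\log\gG$ tends to $N\beta_k$. Comparison with \eqref{eq:Xi} gives $N\beta_k=k(N-k)$.\qed

\end{document}
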